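# Bootstrap-Assisted Inference for the Maximum Score Estimator in Growing Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mukherjee, Banerjee and Ritov (2021) derived rates of convergence for Manski's maximum score estimator when the number $p$ of regressors grows with the sample size $n$, and left inference open. We construct asymptotically exact confidence intervals in that setting. The design is sub-Gaussian but otherwise general, heteroskedasticity is of unknown form, and the choice probability crosses one half at an unknown real order $q\ge1$. Following Cattaneo, Jansson and Nagasawa (2024), we resample the noise in the criterion and replace its mean by an estimate. The procedure uses neither $q$ nor an upper bound on it. Up to logarithms, it is valid uniformly over linear contrasts when $p^{4q+3}/n\to0$, which in the cube root case reads $p^7/n\to0$. Simultaneous intervals are valid under a stronger growth condition. The proof rests on an anti-concentration inequality, with explicit dependence on the dimension, for the near-maximizers of a Gaussian process.

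## 1. Introduction

The maximum score estimator of Manski (1975, 1985) identifies the coefficients of a binary choice model from a conditional median restriction alone. It is also the linear classifier that minimizes the empirical 0–1 loss. With a fixed number of regressors and a nonsingular Hessian, it converges at rate $n^{-1/3}$ to the maximizer of a Gaussian process with quadratic mean (Kim and Pollard, 1990), and the standard bootstrap fails (Abrevaya and Huang, 2005). Valid alternatives in that setting include subsampling (Delgado, Rodríguez-Poo and Wolf, 2001), a smoothed bootstrap (Patra, Seijo and Sen, 2018), and the reshaped bootstrap of Cattaneo, Jansson and Nagasawa (2020).

Mukherjee, Banerjee and Ritov (2021) studied the estimator when $p\to\infty$. They established rates that are minimax up to logarithms, and noted that the inferential questions remained open. The methods just listed are justified by weak convergence to a fixed limit process, and there is no such process when the parameter space changes with $n$. Nor can one rely on asymptotic normality: under our assumptions a coordinate of the estimator may have a Chernoff limit even as $p\to\infty$ (Example 3).

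Several related results address different targets. Rosen and Ura (2025) and Takatsu and Kuchibhotla (2025) build confidence sets for the entire coefficient vector, by finite-sample tests and by sample splitting, respectively. Projecting such sets on a coordinate is generally conservative. Normal limits can be obtained by changing the criterion (Horowitz, 1992; Feng, Duan, Ning and Zhao, 2024; Liu, Liu, Sasaki and Wan, 2026), or, in fixed dimension, under multiway dependence (Chiang and Rafi, 2026). Imaizumi and Otsu (2020) give abstract approximations of $M$-estimators by Gaussian maximizers. We know of no earlier result that gives asymptotically exact intervals from the maximum score estimator with growing $p$ under a general design and general heteroskedasticity.

We obtain such intervals with an idea that Cattaneo, Jansson and Nagasawa (2024) used for monotone function estimators, building on their 2020 paper. Resampling reproduces the fluctuations of a rough criterion but not its mean, so one keeps the former and estimates the latter by numerical differences. They also showed that the mean estimate can adapt to an unknown integer order of flatness below a known bound. Our estimate adapts to any real order $q\geq1$. The resulting approximation is non-asymptotic, holds over polytopes, and permits $p$ to grow polynomially. We do not claim that our growth condition is sharp.

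Two technical results replace the argmax continuous mapping theorem. The first bounds the probability that the near-maximizers of a Gaussian process straddle a hyperplane. It combines shift invariance with the Cameron–Martin theorem, as Cattaneo, Cox, Jansson and Nagasawa (2025) do to exclude atoms of the maximizer. The second compares expected maxima, using the smooth-maximum interpolation of Carmona and Hu (2006), Chatterjee (2006), and Chernozhukov, Chetverikov and Kato (2013). That perturbed expected maxima carry information about the maximizer is also the theme of Pimentel (2014).

Section 2 gives the model and Section 3 the main result. Section 4 constructs the mean estimator, and Section 5 contains examples. Appendix A states the technical results, and Appendix B contains the proofs.

### 1.1. Notation and Definitions

We write $|\cdot|$ for the Euclidean norm, $a^+=\max(a,0)$, and $\operatorname{sgn}(a)=2\cdot 1(a\ge0)-1$. The letter $e$ denotes a unit vector, and $e_1$ is the first coordinate vector. The class $\mathcal P_N$ consists of all intersections of $N$ closed half-spaces of $\mathbb R^p$. The law of one observation is $P$, the empirical measure is $P_n$, and $\mathbb P^*$ denotes probability given the data. Constants $c,C>0$ depend only on the constants in the assumptions and may change from line to line. Throughout, $n\ge3$.

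## 2. Setup

We observe $n$ independent copies of $(Y,W,Z)$, where $W\in\mathbb R$, $Z\in\mathbb R^p$, and
$$Y=\operatorname{sgn}(W+Z'\theta_0+U),\qquad \operatorname{Median}(U\mid W,Z)=0 .$$
Both $p$ and $P$ may depend on $n$. The maximum score estimator $\hat\theta_n$ is any measurable maximizer over $\mathbb R^p$ of
$$\hat S_n(\theta)=\frac1n\sum_{i=1}^nY_i\,1(W_i+Z_i'\theta\ge0).$$
Let $T=W+Z'\theta_0$ and $\mu(s,z)=\mathbb E[Y\mid T=s,Z=z]$.

**Assumption A.** For real constants $K\ge1$ and $q\ge1$ that do not depend on $n$, the following hold.

- **(A1)** $\mathbb E\exp\{(e'Z)^2/K^2\}\le2$ for every $e$.
- **(A2)** Given $Z=z$, $T$ has a density $f(\cdot|z)$ that is bounded by $K$ and $K$-Lipschitz.
- **(A3)** $s\mu(s,z)\ge0$ and $|\mu(s,z)f(s|z)-g(s,z)|\le K|s|^{q+1}$, where
$$g(s,z)=h_+(z)(s^+)^q-h_-(z)((-s)^+)^q,\qquad 0\le h_\pm(z)\le Kf(0|z).$$
- **(A4)** $M(v)\ge|v|^{q+1}/K$ for every $v$, where
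$$M(v)=\mathbb E\int_0^{-Z'v}g(s,Z)\,ds .$$

No smoothness in $z$ is required, and $Z$ may contain an intercept and discrete regressors. The function $M$ is positively homogeneous of degree $q+1$ and need not be symmetric. Condition (A4) does require the order of flatness to be the same in all directions.

Let $G$ be the continuous centered Gaussian process on $\mathbb R^p$ with $G(0)=0$ and
$$\mathbb E\{G(u)-G(v)\}^2=\gamma(u-v),\qquad \gamma(v)=\mathbb E[f(0|Z)|Z'v|].$$
Define
$$H_n=n^{-1/2}G-M,\qquad V_n=\operatorname*{argmax}_{v\in\mathbb R^p}H_n(v).$$
The maximizer exists and is unique almost surely (Section B.1). If $p$ and $P$ are fixed, $q=1$ and $h_+=h_-$, then $n^{1/3}V_n$ has the limit law of Kim and Pollard (1990).

Our bounds involve the sequences
$$\kappa_n=\frac{p\log n}{n},\qquad r_n=\kappa_n^{1/(2q+1)},\qquad \delta_n=r_n^{q+3/2}\log n,\qquad \omega_n=p\,r_n^{1/2}(\log n)^{2+q/2}.$$
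Note that $\omega_n\to0$ if and only if $p^{4q+3}(\log n)^{2q^2+9q+5}/n\to0$.

## 3. Bootstrap-Assisted Distributional Approximation

Let $\xi_1,\dots,\xi_n$ be independent Rademacher variables, independent of the data. Let $\hat S_n^*$ be the version of $\hat S_n$ in which observation $i$ has weight $1+\xi_i$. Given an estimator $\tilde M_n$ of $M$, define the reshaped criterion
$$\tilde S_n^*(\theta)=\hat S_n^*(\theta)-\hat S_n(\theta)-\tilde M_n(\theta-\hat\theta_n).$$
Let $\tilde\theta_n^*$ be any measurable point at which $\tilde S_n^*$ is within $1/n$ of its supremum.

### 3.1. Heuristics

Near the decision boundary the responses behave almost like fair coins. On a ball of radius proportional to $r_n$, the function $v\mapsto\hat S_n(\theta_0+v)-\hat S_n(\theta_0)$ is therefore close to a Rademacher process minus $M$. The reshaped criterion has the same form, with the Rademacher process centered at $\hat\theta_n$.

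We do not couple these processes with $H_n$. Instead we compare their expected maxima after adding a function $\varphi$, and find that they agree up to $O(\delta_n)$. Let $\varphi$ be $t$ times a smoothed indicator of a polytope. Adding $\varphi$ raises the expected maximum by roughly $t$ times the probability that the maximizer lies in the polytope. This description fails only when near-maximizers lie close to a face, or on both sides of it. Bounding the probability of that event and optimizing over $t$ gives the result.

### 3.2. Main Result

**Assumption B.** There are constants $K$ and $K_R$, $R\ge1$, not depending on $n$, such that with probability at least $1-K/n$:

- **(B1)** $\tilde M_n\ge0$, $\tilde M_n(0)=0$, and $\tilde M_n(v)\ge r_n^{q-1}|v|^2/K$ whenever $|v|\ge r_n$;
- **(B2)** $\sup_{|v|\le Rr_n}|\tilde M_n(v)-M(v)|\le K_R\delta_n$ for every $R\ge1$.

**Theorem 1.** *Suppose Assumptions A and B hold. Then, for every $N\ge1$,*
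$$\sup_{\Pi\in\mathcal P_N}\big|\mathbb P[\hat\theta_n-\theta_0\in\Pi]-\mathbb P[V_n\in\Pi]\big|\le C(N^2\omega_n)^{1/3},\tag{1}$$
*and, with probability at least $1-C/n$,*
$$\sup_{\Pi\in\mathcal P_N}\big|\mathbb P^*[\tilde\theta_n^*-\hat\theta_n\in\Pi]-\mathbb P[V_n\in\Pi]\big|\le C(N^2\omega_n)^{1/3}.\tag{2}$$

The statement involves no normalization, so the user need not know how fast a particular contrast converges. Let $Q_a^*(e)$ be the $a$-quantile of $e'(\tilde\theta_n^*-\hat\theta_n)$ under $\mathbb P^*$, and let $Q_a^*$ be that of $\|\tilde\theta_n^*-\hat\theta_n\|_\infty$. Put
$$\mathsf{CI}_{1-\alpha}(e)=\big[e'\hat\theta_n-Q^*_{1-\alpha/2}(e),\;e'\hat\theta_n-Q^*_{\alpha/2}(e)\big].$$

**Corollary 1.** *Under Assumptions A and B, for every $\alpha\in(0,1)$,*
$$\sup_{e}\big|\mathbb P[e'\theta_0\in\mathsf{CI}_{1-\alpha}(e)]-(1-\alpha)\big|\le C\omega_n^{1/3},$$
$$\big|\mathbb P[\|\hat\theta_n-\theta_0\|_\infty\le Q^*_{1-\alpha}]-(1-\alpha)\big|\le C(p^2\omega_n)^{1/3}.$$
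*If $\omega_n\to0$, then the length of $\mathsf{CI}_{1-\alpha}(e)$ is $O_{\mathbb P}(r_n)$.*

## 4. Implementation

Because $M$ is homogeneous, it is determined by its degree and by its values on one sphere. Both can be estimated from the differences
$$\hat\Lambda_n(w)=\hat S_n(\hat\theta_n)-\hat S_n(\hat\theta_n+w)\ge0 .$$
To estimate the degree we compare two scales, in the spirit of the rate estimation of Bertail, Politis and Romano (1999). For $\tau>0$, let
$$\hat q_n(\tau)=\max\Big\{1,\ \log_2\frac{\hat\Lambda_n(2\tau e_1)}{\hat\Lambda_n(\tau e_1)}-1\Big\},$$
with $\hat q_n(\tau)=1$ if either difference vanishes. A pilot estimate fixes the step size, which then gives the final estimate:
$$\check q_n=\hat q_n(1/\log n),\qquad \tau_n=\kappa_n^{1/(4\check q_n+2)},\qquad \tilde q_n=\hat q_n(\tau_n).$$
Set $\tilde M_n(0)=0$ and, for $v\neq0$,
$$\tilde M_n(v)=\Big(\frac{|v|}{\tau_n}\Big)^{\tilde q_n+1}\hat\Lambda_n\Big(\tau_n\frac{v}{|v|}\Big).\tag{3}$$

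**Lemma 1.** *Suppose Assumption A holds and $\omega_n\le1$. Then (3) satisfies Assumption B, with constants depending only on $K$ and $q$.*

With the choice (3), Theorem 1 and Corollary 1 therefore hold under Assumption A alone, since their bounds are trivial when $\omega_n>1$. In particular, the intervals are asymptotically exact uniformly over all laws that satisfy Assumption A with given $(K,q)$, provided $\omega_n\to0$. Each bootstrap draw requires a nonconvex optimization, as does $\hat\theta_n$ itself. We do not study computation.

## 5. Examples

In the first two examples, assume (A1) and (A2).

**Example 1 (Heteroskedastic binary choice).** Suppose $U$ has conditional median zero and a conditional density $f_U(u|s,z)$, given $(T,Z)=(s,z)$, that is uniformly bounded and uniformly Lipschitz in $(u,s)$. Then
$$\mu(s,z)=2\int_{-s}^0f_U(u|s,z)\,du,$$
so (A3) holds with $q=1$ and $h_\pm(z)=2f_U(0|0,z)f(0|z)$. Condition (A4) says that the eigenvalues of $\mathbb E[h_+(Z)ZZ']$ are bounded away from zero. The intervals are asymptotically exact if $p^7(\log n)^{16}/n\to0$.

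**Example 2 (Unknown margin exponent).** Let $U=\sigma(Z)U_0$, where $\sigma$ lies between two positive constants. Let $U_0$ be independent of $(W,Z)$, with median zero and density $c_\pm|u|^{q-1}+O(|u|^q)$ as $u\to0\pm$, where $c_\pm>0$. Then (A3) holds with
$$h_\pm(z)=\frac{2c_\mp f(0|z)}{q\,\sigma(z)^q}.$$
By Hölder's inequality, (A4) holds if the eigenvalues of $\mathbb E[f(0|Z)ZZ']$ are bounded away from zero. Here $1/q$ plays the role of the margin exponent of Mammen and Tsybakov (1999).

**Example 3 (A non-normal limit).** Let $T,U,X_1,\dots,X_p$ be independent standard normal variables, let $\zeta$ be an independent Bernoulli$(1/2)$ variable, and let
$$Z=(\zeta X_1,(1-\zeta)X_2,\dots,(1-\zeta)X_p)'.$$
Example 1 applies. The function $M(v)$ is a multiple of $|v|^2$, and $\gamma(v)$ is a multiple of $|v_1|+|(v_2,\dots,v_p)|$. Hence $H_n$ is the sum of independent processes in $v_1$ and in the remaining coordinates. By (1), if $\omega_n\to0$, the first coordinate of $n^{1/3}(\hat\theta_n-\theta_0)$ has a scaled Chernoff limit.

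## Appendix A. Technical Results

We drop the subscript $n$ from $\kappa,r,\delta,\omega$ and $H$, and put $L=r\sqrt{\log n}$. Throughout the appendices Assumption A holds, $\omega\le1$, and $n$ exceeds a constant. The remaining cases of the main results follow by enlarging the constants.

Since $\omega\le1$ gives $p\le r^{-1/2}$, we have $r\le n^{-c}$. We also have
$$1/n\le\kappa\le r^{q+3/2}\le\delta\le r^{q+1}=\sqrt{\kappa r},\qquad \omega=\delta nL^q\ge\delta/r^{q+1}.\tag{4}$$
Let $B=\{v:|v|\le\rho\}$, where $\rho=C_1r$ and $C_1\ge2$ is a sufficiently large constant.

### A.1. Anti-Concentration of Near-Maximizers

Let $\mathcal V_t=\{v:H(v)\ge\sup H-t\}$.

**Lemma A.1.** *Let $\delta\le t\le r^{q+1}$ and $\eta=(t/L^{q-1})^{1/2}$. For every $e$ and $x\in\mathbb R$,*
$$\mathbb P\Big[\min_{v\in\mathcal V_t}e'v\le x+\eta\ \text{ and }\ \max_{v\in\mathcal V_t}e'v\ge x-\eta\Big]\le C(tnL^q)^{1/2}.$$

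### A.2. Comparison of Expected Maxima

Let $I(v)=1(T+Z'v\ge0)$, with sample values $I_i(v)$, and let $A(u,v)=\{I(u)\ne I(v)\}$. For independent Rademacher variables $\varepsilon_i$, define
$$R_u(v)=\frac1n\sum_{i=1}^n\varepsilon_i\{I_i(u+v)-I_i(u)\}.$$

**Lemma A.2.** *Fix design points $(T_i,Z_i)_{i\le n}$ such that*
$$|P_nA(u,v)-PA(u,v)|\le C\{\sqrt{\kappa PA(u,v)}+\kappa\}\quad\text{for all }u,v.\tag{5}$$
*Then, for every $u\in B$ and every $2$-Lipschitz $d:B\to\mathbb R$,*
$$\Big|\mathbb E_\varepsilon\sup_B(R_u+d)-\mathbb E\sup_B(n^{-1/2}G+d)\Big|\le Cr^{q+3/2}.$$

### A.3. Results Taken from the Literature

Besides the inequalities of Hoeffding, Dudley and Borell, we use the following.

**(F1) Relative deviations** (Boucheron, Bousquet and Lugosi, 2005, Theorem 5.1). Suppose a class of sets picks out at most $m$ subsets of any $2n$ points. Then, with probability at least $1-2/n$, every set $A$ in the class satisfies
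$$|P_nA-PA|\le2\{\max(PA,P_nA)\log(4nm)/n\}^{1/2}.$$

**(F2) Gaussian comparison** (Chatterjee, 2005; Adler and Taylor, 2007, Theorem 2.2.5). Let $X,X'$ be Gaussian vectors in $\mathbb R^m$ with the same mean. If $|\operatorname{Var}(X_i-X_j)-\operatorname{Var}(X'_i-X'_j)|\le a$ for all $i,j$, then
$$|\mathbb E\max_i X_i-\mathbb E\max_i X'_i|\le\sqrt{a\log m}.$$

**(F3) Cameron–Martin.** Adding the mean density $k\in L^2(\nu)$ to a Gaussian white noise with intensity $\nu$ changes its law by at most $\|k\|_{L^2(\nu)}$ in total variation.

**(F4) Uniqueness** (Kim and Pollard, 1990, Lemma 2.6). A continuous Gaussian process on $\mathbb R^p$ whose increments have nonzero variance almost surely has at most one maximizer.

## Appendix B. Proofs

### B.1. Preliminary Bounds

*Population quantities.* Given $Z$, the event $A(u,v)$ says that $T$ lies between $-Z'u$ and $-Z'v$. Thus (A1) and (A2) give
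$$PA(u,v)\le C|u-v|,\qquad |PA(u,v)-\gamma(u-v)|\le C(|u|+|v|)|u-v|.\tag{6}$$
Let $\Lambda(v)=\mathbb E[Y\{I(0)-I(v)\}]$. By the sign condition in (A3),
$$\Lambda(v)=\mathbb E\big[|\mu(T,Z)|1_{A(0,v)}\big]=\mathbb E\int_0^{-Z'v}\mu(s,Z)f(s|Z)\,ds .$$
In particular, $\Lambda$ is nondecreasing along rays from the origin. Together with (A1), (A3) and (A4), this yields
$$|\Lambda(v)-M(v)|\le C|v|^{q+2},\qquad \Lambda(v)\ge c\min(|v|^{q+1},1),\tag{7}$$
$$|M(u)-M(v)|\le C(|u|+|v|)^q|u-v|.\tag{8}$$
Let $J=\mathbb E[f(0|Z)ZZ']$. By (A3), (A4) and Cauchy–Schwarz,
$$1/K\le M(e)\le K\,\mathbb E[f(0|Z)|Z'e|^{q+1}]\le C(e'Je)^{1/2}.$$
Hence $\|J^{-1}\|\le C$, and $\gamma(v)>0$ for $v\neq0$.

*Localization of $H$.* Since $\gamma(v)\le C|v|$, the variable $\sup_{|v|\le2s}G(v)$ has mean at most $C\sqrt{ps}$. It has Gaussian tails about its mean, with variance proxy $Cs$. For $s=2^j\rho$ and $|v|>s$, (A4) gives
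$$n^{1/2}M(v)/2\ge c(n\kappa s)^{1/2}(s/r)^{q+1/2}\ge cC_12^j(sp\log n)^{1/2}.$$
Define
$$\Xi=\Big[\sup_{v\notin B}\{n^{-1/2}G(v)-M(v)/2\}\Big]^+ .$$
For large $C_1$, the shell $s<|v|\le 2s$ contributes at most $n^{-4^j}$ to $\mathbb P[\Xi>0]$ and at most $C2^{j/2}n^{-4^j}$ to $\mathbb E\Xi$. Summing over $j\ge0$,
$$\mathbb P[\Xi>0]+\mathbb E\Xi\le C/n.\tag{9}$$
Thus $H(v)\to-\infty$ as $|v|\to\infty$, so $V_n$ exists. It is unique by (F4).

On $\{\Xi=0\}$ we have $H\le-M/2<-r^{q+1}$ outside $B$, whereas $H(0)=0$. Therefore
$$\mathbb P[\mathcal V_t\not\subset B]\le C/n\qquad\text{for }t\le r^{q+1}.\tag{10}$$

### B.2. Proof of Lemma A.1

Let $E_+=\{\max_{\mathcal V_t}e'v\ge x-\eta\}$ and $E_-=\{\min_{\mathcal V_t}e'v\le x+\eta\}$. We shall prove that
$$\mathbb P[E_+]\le\mathbb P[e'V_n>x]+C(tnL^q)^{1/2}.\tag{11}$$
Replacing $(e,x)$ by $(-e,-x)$ gives the same bound for $\mathbb P[E_-]$, with $\mathbb P[e'V_n<x]$ on the right. Since $E_+\cup E_-$ is certain, the lemma then follows from
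$$\mathbb P[E_+\cap E_-]=\mathbb P[E_+]+\mathbb P[E_-]-1 .$$

*Step 1: shifting and tilting.* Note that $\eta\le r$. Put $b=2t/\eta=2\eta L^{q-1}$ and
$$H^\dagger(w)=H(w-2\eta e)-H(-2\eta e)+b\,e'w .$$
On $E_+\cap\{\mathcal V_t\subset B\}$, choose $v\in\mathcal V_t$ with $e'v\ge x-\eta$, and let $w=v+2\eta e$. Then $w\in2B$ and $e'w\ge x+\eta$. For every $\bar w$ with $e'\bar w\le x$,
$$H^\dagger(w)-H^\dagger(\bar w)\ge-t+b\eta=t.\tag{12}$$
Since $G$ has stationary increments, $H^\dagger=H^\circ+\ell$, where $H^\circ$ has the law of $H$ and
$$\ell(w)=M(w)-M(w-2\eta e)+M(-2\eta e)+b\,e'w .$$

*Step 2: representing $\ell$.* A change of variables and the definition of $J$ give
$$\ell(w)=\mathbb E\int_0^{-Z'w}k(s,Z)\,ds,$$
where
$$k(s,z)=g(s,z)-g(s+2\eta z'e,z)-bf(0|z)z'J^{-1}e .$$
Because $q\ge1$ and $h_\pm\le Kf(0|\cdot)$,
$$|k(s,z)|\le Cf(0|z)\,\eta\,\big\{|z'e|(|s|+\eta|z'e|)^{q-1}+L^{q-1}|z'J^{-1}e|\big\}.\tag{13}$$
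Let $k^\circ(s,z)=k(s,z)1(|s|\le C_2L)$, and define $\ell^\circ$ from $k^\circ$ as $\ell$ is defined from $k$. For $w\in2B$, (13), Cauchy–Schwarz and (A1) give
$$|\ell(w)-\ell^\circ(w)|\le C\,\mathbb P[|Z'w|>C_2L]^{1/2}\le1/(3n)\le t/3,$$
provided the constant $C_2$ is large enough.

Let $\mathcal E$ be the set of continuous functions on $2B$ whose supremum over $\{e'w>x\}$ exceeds their supremum over $\{e'w\le x\}$, with $\sup\emptyset=-\infty$. By (12), $H^\circ+\ell^\circ\in\mathcal E$ on $E_+\cap\{\mathcal V_t\subset B\}$.

*Step 3: changing the measure.* Take a white noise with intensity $\nu(ds,dz)=f(0|z)\,ds\,P_Z(dz)$. Its integrals of the functions
$$\chi_w(s,z)=1(0<s\le-z'w)-1(-z'w<s\le0)$$
form a version of $G$. Adding the mean density $n^{1/2}k^\circ/f(0|\cdot)$ to the noise, with $0/0=0$, adds $\ell^\circ$ to $n^{-1/2}G$. By (13) and $\eta\le L$, the squared $L^2(\nu)$ norm of this density is
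$$n\,\mathbb E\int_{|s|\le C_2L}\frac{k(s,Z)^2}{f(0|Z)}\,ds\le CnL\,\eta^2L^{2q-2}=CtnL^q .$$
By (F3) and (10),
$$\mathbb P[E_+]\le\mathbb P[H\in\mathcal E]+C(tnL^q)^{1/2}+C/n .$$
If $H\in\mathcal E$ and $V_n\in B$, then $e'V_n>x$. Since $1/n\le(tnL^q)^{1/2}$, another use of (10) proves (11). ∎

### B.3. Proof of Lemma A.2

*Step 1: discretization.* Let $B_\kappa$ be a $\kappa$-net of $B$ with $\log|B_\kappa|\le Cp\log n=Cn\kappa$. If $|v-v'|\le\kappa$, then (5) and (6) give
$$|R_u(v)-R_u(v')|\le P_nA(u+v,u+v')\le C\kappa .$$
Dudley's inequality bounds the expected modulus of continuity of $n^{-1/2}G$ on $B$, at distance $\kappa$, by $C(\kappa p\log n/n)^{1/2}=C\kappa$. Replacing $B$ by $B_\kappa$ therefore changes each expected supremum by at most $C\kappa$.

*Step 2: Gaussian multipliers.* Let $D_i(v)=I_i(u+v)-I_i(u)$ and $\beta=r^{q/2}\le1$. For $x\in\mathbb R^n$, define
$$F(x)=\frac1\beta\log\sum_{v\in B_\kappa}\exp\Big\{\beta\Big(\sum_ix_iD_i(v)+nd(v)\Big)\Big\}.$$
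This differs from $\max_{B_\kappa}\{\sum_ix_iD_i+nd\}$ by at most $Cn\kappa/\beta$.

Normalize the summands in $F(x)$ to obtain a probability measure on $B_\kappa$, and let $\pi_i(x)$ be the mass it gives to $\{D_i\ne0\}$. For fixed $i$, $D_i$ takes values in $\{0,1\}$ or in $\{-1,0\}$. We use three facts.

1. The derivative $\partial_i^4F$ is $\beta^3$ times the fourth cumulant of a Bernoulli$(\pi_i)$ variable, so $|\partial_i^4F|\le\beta^3\pi_i$.
2. Changing $x_i$ by $y$ multiplies $\pi_i$ by a factor between $\exp(-\beta|y|)$ and $\exp(\beta|y|)$.
3. By (5) and (6), $\sum_i\pi_i(x)\le n\max_{v\in B}P_nA(u,u+v)\le Cnr$.

For $\lambda\in[0,1]$, let $x^\lambda$ have independent coordinates, each standard normal with probability $\lambda$ and Rademacher otherwise. The derivative of $\mathbb EF(x^\lambda)$ in $\lambda$ is a sum over $i$. Its $i$th term is the change in $\mathbb EF$ when coordinate $i$ is made normal instead of Rademacher.

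Expand $F$ to third order about $x_i=0$. The two laws have the same first three moments. By facts 1 and 2, the $i$th term is therefore at most
$$C\beta^3\,\mathbb E\big[\pi_i(x^\lambda)|_{x_i=0}\big]\le C\beta^3\,\mathbb E\pi_i(x^\lambda)$$
in absolute value. Fact 3 then gives $|\mathbb EF(x^1)-\mathbb EF(x^0)|\le C\beta^3nr$.

Dividing by $n$, we see that replacing the $\varepsilon_i$ by standard normal variables changes $\mathbb E\max_{B_\kappa}(R_u+d)$ by at most
$$C(\beta^3r+\kappa/\beta)=Cr^{3q/2+1}\le Cr^{q+3/2}.$$

*Step 3: covariances.* With normal multipliers, $R_u(v)-R_u(v')$ has variance $n^{-1}P_nA(u+v,u+v')$. By (5) and (6), for $v,v'\in B$ this differs from $n^{-1}\gamma(v-v')$ by at most
$$Cn^{-1}(\sqrt{\kappa r}+\kappa+r^2)\le Cr^2/n .$$
By (F2), the two expected maxima over $B_\kappa$ differ by at most $C(r^2\kappa)^{1/2}=Cr^{q+3/2}$. ∎

### B.4. Proof of Theorem 1

*Step 1: a representation of the responses.* Let $\varepsilon_i$ be Rademacher and $\zeta_i$ uniform on $[0,1]$, all independent of each other and of the design. Without changing the law of the data, we may take
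$$Y_i=\begin{cases}\operatorname{sgn}T_i&\text{if }\zeta_i\le|\mu(T_i,Z_i)|,\\ \varepsilon_i&\text{otherwise.}\end{cases}$$
Let $E=\{\zeta\le|\mu(T,Z)|,\ \varepsilon\ne\operatorname{sgn}T\}$. On $E$ we have $Y-\varepsilon=2\operatorname{sgn}T$, and elsewhere $Y=\varepsilon$. On $A(0,v)$ we have $I(v)-I(0)=-\operatorname{sgn}T$. Consequently,
$$\hat S_n(\theta_0+v)-\hat S_n(\theta_0)=R_0(v)-2P_n(A(0,v)\cap E),\qquad 2P(A(0,v)\cap E)=\Lambda(v).\tag{14}$$

*Step 2: uniform deviations.* Consider the sets $\{I(u)=1,I(v)=0\}$ and their intersections with $E$, $\{Y=1\}$ or $\{Y=-1\}$. By Sauer's lemma for half-spaces, this class picks out at most $\exp(Cn\kappa)$ subsets of any $2n$ points. By (F1), with probability at least $1-C/n$, each set $A$ in the class satisfies $|P_nA-PA|\le C(\sqrt{\kappa PA}+\kappa)$.

On that event, (5) holds and, for all $u,v$,
$$|2P_n(A(0,v)\cap E)-\Lambda(v)|\le C\{\sqrt{\kappa\Lambda(v)}+\kappa\},\tag{15}$$
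$$|\hat S_n(\theta_0+u)-\hat S_n(\theta_0+v)+\Lambda(u)-\Lambda(v)|\le C\{\sqrt{\kappa|u-v|}+\kappa\}.\tag{16}$$
Now fix a design satisfying (5). Apply Hoeffding's inequality with a union bound over the at most $\exp(Cn\kappa)$ distinct vectors $(I_i(u+v)-I_i(u))_{i\le n}$. With conditional probability at least $1-1/n$, for all $u,v$,
$$|R_u(v)|\le C\sqrt{\kappa P_nA(u,u+v)}\le C\{\sqrt{\kappa\min(|v|,1)}+\kappa\}.\tag{17}$$

*Step 3: both estimators are near-maximizers.* Let $\hat v=\hat\theta_n-\theta_0$. The left side of the first identity in (14) is nonnegative at $\hat v$. By (7), (15) and (17),
$$c\min(|\hat v|^{q+1},1)\le C\{\sqrt{\kappa\min(|\hat v|,1)}+\kappa\}.$$
Hence $|\hat v|\le Cr$, and $\hat v\in B$ if $C_1$ is large. On $B$, (7) and (15) show that the criterion in (14) differs from $R_0-M$ by at most $C(r^{3q/2+1}+r^{q+2})\le C\delta$. Thus, with probability at least $1-C/n$,
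$$\hat v\in B,\qquad (R_0-M)(\hat v)\ge\sup_B(R_0-M)-C\delta.\tag{18}$$

Next, fix data for which (5), (B1), (B2) and $\hat v\in B$ hold. Such data have probability at least $1-C/n$. Given the data, the products $\xi_iY_i$ are independent Rademacher variables. Using them as multipliers,
$$\tilde S_n^*(\hat\theta_n+v)-\tilde S_n^*(\hat\theta_n)=R_{\hat v}(v)-\tilde M_n(v).$$
On the event (17), condition (B1) bounds the right side, for $|v|\ge r$, by
$$r^{q+1}\{C(|v|/r)^{1/2}-(|v|/r)^2/K\}.$$
If $C_1$ is large, this is below $-1/n$ outside $B$. Put $v^*=\tilde\theta_n^*-\hat\theta_n$. By (B2), with $\mathbb P^*$-probability at least $1-1/n$,
$$v^*\in B,\qquad (R_{\hat v}-M)(v^*)\ge\sup_B(R_{\hat v}-M)-C\delta.\tag{19}$$

*Step 4: from maximizers to maxima.* Let $\varphi:\mathbb R^p\to[0,1]$ be $1$-Lipschitz. On the event (18),
$$\varphi(\hat v)\le\sup_B(R_0-M+\varphi)-\sup_B(R_0-M)+C\delta .$$
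The difference of suprema always lies in $[0,1]$. By (8), $M$ is $1$-Lipschitz on $B$. Take expectations, condition on the design, and apply Lemma A.2 with $d=\varphi-M$ and with $d=-M$. This gives
$$\mathbb E\varphi(\hat v)\le\mathbb E\sup_B(H+\varphi)-\mathbb E\sup_BH+C\delta+C/n .$$
Since $\sup H\le\sup_BH+\Xi$, it follows from (4) and (9) that
$$\mathbb E\varphi(\hat v)\le\mathbb E[\sup(H+\varphi)-\sup H]+C\delta.\tag{20}$$
For the data fixed in Step 3, the same argument starting from (19) proves (20) with $\mathbb E^*\varphi(v^*)$ on the left.

*Step 5: polytopes.* We may assume that $N^2\omega\le1$. Put $t=\delta(N^2\omega)^{-1/3}$. By (4), $\delta\le t\le\delta/\omega\le r^{q+1}$. Take $\eta$ as in Lemma A.1, and note that $t/\eta\le1$.

Write $\Pi=\{m\le0\}$, where $m(v)=\max_{j\le N}(a_j'v-x_j)$ and $|a_j|=1$. Let $\mathcal U$ be the union of the events in Lemma A.1 for the $N$ pairs $(a_j,x_j)$. Then
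$$\mathbb P[\mathcal U]\le CN(tnL^q)^{1/2}=C(N^2\omega)^{1/3}.\tag{21}$$
Outside $\mathcal U$, for each $j$, either $a_j'v<x_j-\eta$ throughout $\mathcal V_t$ or $a_j'v>x_j+\eta$ throughout $\mathcal V_t$.

Let $\varphi=t\min\{1,(1-m/\eta)^+\}$, which is $1$-Lipschitz and equals $t$ on $\Pi$. If $\mathcal U$ fails and $V_n\notin\Pi$, then $\varphi=0$ on $\mathcal V_t$. Points outside $\mathcal V_t$ satisfy $H+\varphi<\sup H$, so in this case $\sup(H+\varphi)=\sup H$. In all cases, therefore,
$$\sup(H+\varphi)-\sup H\le t\{1(V_n\in\Pi)+1_{\mathcal U}\}.$$
Substituting in (20) and using (21),
$$\mathbb P[\hat v\in\Pi]\le\mathbb P[V_n\in\Pi]+\mathbb P[\mathcal U]+C\delta/t\le\mathbb P[V_n\in\Pi]+C(N^2\omega)^{1/3}.$$
Now take $\varphi=t\min\{1,(1+m/\eta)^+\}$. It equals $t$ outside $\Pi$, and it vanishes on $\mathcal V_t$ when $\mathcal U$ fails and $V_n\in\Pi$. The same argument gives the same inequality for the complement of $\Pi$. This proves (1).

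The bootstrap version of (20) proves (2) in the same way, on an event that does not depend on $\Pi$. ∎

### B.5. Proof of Lemma 1

Work on the event on which (16) holds and $|\hat v|\le Cr$. Its probability is at least $1-C/n$, and its construction did not use Assumption B.

Let $|w|=\tau\in[r,1]$. By (16), (7) and (8),
$$\hat\Lambda_n(w)=M(w)+O\big(r\tau^q+\tau^{q+2}+\sqrt{\kappa\tau}\big).$$
Since $\sqrt{\kappa\tau}=\tau^{q+1}(r/\tau)^{q+1/2}\le r\tau^q$, (A4) gives, uniformly in $w$,
$$\hat\Lambda_n(w)=M(w)\{1+O(r/\tau+\tau)\}.\tag{22}$$
By homogeneity of $M$, it follows that $|\hat q_n(\tau)-q|\le C(r/\tau+\tau)$ whenever $r/\tau+\tau$ is below a small constant.

As $r\le n^{-c}$, we obtain $|\check q_n-q|\le C/\log n$. Because $|\log\kappa|\le\log n$, this implies $cr^{1/2}\le\tau_n\le Cr^{1/2}$. Hence $|\tilde q_n-q|\le Cr^{1/2}$ and
$$(r/\tau_n)^{\tilde q_n-q}=1+O(r^{1/2}\log n).$$
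Writing $y=|v|/r$, we conclude from (3) and (22) that, uniformly in $v\ne0$,
$$\tilde M_n(v)=\{1+O(r^{1/2}\log n)\}\,r^{q+1}y^{\tilde q_n+1}M(v/|v|).$$
Since $\tilde q_n\ge1$, this gives (B1).

Finally, $M(v)=r^{q+1}y^{q+1}M(v/|v|)$. For $0<y\le R$, the difference $|y^{\tilde q_n+1}-y^{q+1}|$ is at most $|\tilde q_n-q|$ times a constant depending only on $R$ and $q$. This gives (B2). ∎

### B.6. Proof of Corollary 1

Let $\psi(v)=e'v$ and $N=1$, or let $\psi(v)=\|v\|_\infty$ and $N=2p$. Put $\Delta=C(N^2\omega)^{1/3}$. Let $F$ be the distribution function of $\psi(V_n)$, with quantiles $x_a$. By (21), the jumps of $F$ are at most $\Delta$.

Let $x_a^*$ be the bootstrap quantiles of $\psi(v^*)$. By (2), with probability at least $1-C/n$,
$$x_{a-\Delta}\le x_a^*\le x_{a+\Delta},$$
where quantiles at levels outside $(0,1)$ are read as $\pm\infty$. By (1),
$$a-3\Delta-C/n\le\mathbb P[\psi(\hat v)<x_a^*]\le\mathbb P[\psi(\hat v)\le x_a^*]\le a+3\Delta+C/n .$$
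Both coverage bounds follow. Finally, (19) gives $|Q_a^*(e)|\le\rho$ for $1/n<a<1-1/n$, with probability at least $1-C/n$. This bounds the length of the interval. ∎

## References

Abrevaya, J. and Huang, J. (2005). On the bootstrap of the maximum score estimator. *Econometrica* **73**, 1175–1204.

Adler, R. J. and Taylor, J. E. (2007). *Random Fields and Geometry*. Springer.

Bertail, P., Politis, D. N. and Romano, J. P. (1999). On subsampling estimators with unknown rate of convergence. *J. Amer. Statist. Assoc.* **94**, 569–579.

Boucheron, S., Bousquet, O. and Lugosi, G. (2005). Theory of classification: a survey of some recent advances. *ESAIM Probab. Stat.* **9**, 323–375.

Carmona, P. and Hu, Y. (2006). Universality in Sherrington–Kirkpatrick's spin glass model. *Ann. Inst. H. Poincaré Probab. Statist.* **42**, 215–222.

Cattaneo, M. D., Cox, G. F., Jansson, M. and Nagasawa, K. (2025). Continuity of the distribution function of the argmax of a Gaussian process. arXiv:2501.13265.

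Cattaneo, M. D., Jansson, M. and Nagasawa, K. (2020). Bootstrap-based inference for cube root asymptotics. *Econometrica* **88**, 2203–2219.

Cattaneo, M. D., Jansson, M. and Nagasawa, K. (2024). Bootstrap-assisted inference for generalized Grenander-type estimators. *Ann. Statist.* **52**, 1509–1533.

Chatterjee, S. (2005). An error bound in the Sudakov–Fernique inequality. arXiv:math/0510424.

Chatterjee, S. (2006). A generalization of the Lindeberg principle. *Ann. Probab.* **34**, 2061–2076.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* **41**, 2786–2819.

Chiang, H. D. and Rafi, A. (2026). Maximum score and non-smooth M-estimators with multiway dependence. arXiv:2604.10232.

Delgado, M. A., Rodríguez-Poo, J. M. and Wolf, M. (2001). Subsampling inference in cube root asymptotics with an application to Manski's maximum score estimator. *Econom. Lett.* **73**, 241–250.

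Feng, H., Duan, J., Ning, Y. and Zhao, J. (2024). Test of significance for high-dimensional thresholds with application to individualized minimal clinically important difference. *J. Amer. Statist. Assoc.* **119**.

Horowitz, J. L. (1992). A smoothed maximum score estimator for the binary response model. *Econometrica* **60**, 505–531.

Imaizumi, M. and Otsu, T. (2020). On Gaussian approximation for M-estimator. arXiv:2012.15678.

Kim, J. and Pollard, D. (1990). Cube root asymptotics. *Ann. Statist.* **18**, 191–219.

Liu, N., Liu, Y., Sasaki, Y. and Wan, Y. (2026). Root-$n$ asymptotically normal maximum score estimation. arXiv:2604.13399.

Mammen, E. and Tsybakov, A. B. (1999). Smooth discrimination analysis. *Ann. Statist.* **27**, 1808–1829.

Manski, C. F. (1975). Maximum score estimation of the stochastic utility model of choice. *J. Econometrics* **3**, 205–228.

Manski, C. F. (1985). Semiparametric analysis of discrete response: asymptotic properties of the maximum score estimator. *J. Econometrics* **27**, 313–333.

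Mukherjee, D., Banerjee, M. and Ritov, Y. (2021). Optimal linear discriminators for the discrete choice model in growing dimensions. *Ann. Statist.* **49**, 3324–3357.

Patra, R. K., Seijo, E. and Sen, B. (2018). A consistent bootstrap procedure for the maximum score estimator. *J. Econometrics* **205**, 488–507.

Pimentel, L. P. R. (2014). On the location of the maximum of a continuous stochastic process. *J. Appl. Probab.* **51**, 152–161.

Rosen, A. M. and Ura, T. (2025). Finite sample inference for the maximum score estimand. *Rev. Econ. Stud.*

Takatsu, K. and Kuchibhotla, A. K. (2025). Bridging root-$n$ and non-standard asymptotics: adaptive inference in M-estimation. arXiv:2501.07772.
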